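\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Smooth Cahn-Hoffman facets]{Approximation by smooth Cahn-Hoffman facets and the level set
curvature flow for an arbitrary anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Giga and Po\v z\'ar proved that every facet can be approximated by a facet carrying a Cahn-Hoffman
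vector field with divergence in $L^2$. We show that for every crystalline anisotropy, in every
dimension, both the facet and the vector field can be taken of class $C^\infty$, with
scale-invariant bounds and with tangent Wulff shapes on both sides of the boundary. This does not
extend to all anisotropies: in dimensions $n\geq3$, approximation with a Lipschitz vector field is
impossible for a Baire generic anisotropy.

We also prove a comparison principle that needs no regular facets. It gives the well-posedness of
the level set formulation of $V=f(\nu,\kappa_W)$ for every anisotropy $W$ and every continuous $f$
that is nondecreasing in the curvature.
\end{abstract}

\maketitle

\section{Introduction}

We ask how regular a Cahn-Hoffman vector field can be made if the underlying set may be changed
slightly. For the Euclidean norm the answer is simple: one smooths the set and extends its unit
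normal. If the Wulff shape is a polytope, smoothing does not help. On a round sphere, for instance,
the Cahn-Hoffman vector has to jump between the vertices of the polytope.

By an \emph{anisotropy} we mean a convex, positively one-homogeneous function
$W:\Rn\to[0,\infty)$ that vanishes only at the origin. It need not be even. It is the support
function of its \emph{Wulff shape} $K:=\partial W(0)$, and
\[
\partial W(p)=\set{\xi\in K: p\cdot(\xi-\xi')\geq0\text{ for all }\xi'\in K}.
\]
We call $W$ \emph{crystalline} if $K$ is a polytope. A \emph{Cahn-Hoffman vector field} for a
Lipschitz function $\psi$ is a measurable $z$ with $z\in\partial W(\nabla\psi)$ a.e. We use the
notion of facet from \cite{GP18}.

\begin{definition}
A \emph{facet} $(A,\chi)$ consists of a compact set $A\subset\Rn$ and a function
$\chi:\Rn\to\set{-1,0,1}$ that vanishes exactly on $A$ and is continuous on $A^c$. It is an
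\emph{$L^2$ Cahn-Hoffman facet} if on some open set $U\supset A$ there is a Lipschitz function
$\psi$ with $\sign\psi=\chi$ that has a Cahn-Hoffman vector field $z$ with $\divo z\in L^2(U)$. It
is a \emph{Lipschitz Cahn-Hoffman facet} if $z$ can be taken Lipschitz. A facet $(G,\tilde\chi)$ is
a \emph{$\rho$-approximation} of $(A,\chi)$ if
\[
\chi(x)\leq\tilde\chi(x)\leq\sup_{|y-x|\leq\rho}\chi(y),\qquad x\in\Rn.
\]
\end{definition}

The main theorem of Giga and Po\v z\'ar \cite[Theorem~1.3]{GP18} states that every facet has an
$L^2$ Cahn-Hoffman $\rho$-approximation. It gives no continuity of $z$ and no regularity of
$\partial G$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $W$ be an anisotropy on $\Rn$, $n\geq1$. For every facet $(A,\chi)$ and $\rho>0$ there exist a
$\rho$-approximation $(G,\tilde\chi)$, a Lipschitz function $\psi$ on $\Rn$ with
$\sign\psi=\tilde\chi$, and a Cahn-Hoffman vector field $z$ for $\psi$ such that
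\begin{enumerate}
\item[(a)] $\|\divo z\|_{L^\infty(\Rn)}\leq C/\rho$.
\end{enumerate}
If $W$ is crystalline, they can be chosen so that in addition:
\begin{enumerate}
\item[(b)] $\psi$ and $z$ are of class $C^\infty$, and $|\nabla^jz|\leq C_j\rho^{-j}$ for all
$j\geq0$;
\item[(c)] $G$ has $C^\infty$ boundary with outer normal $\nu$, and $z\in\partial W(\pm\nu)$ at
every point of $\partial\set{\tilde\chi=\pm1}$;
\item[(d)] if $D=\set{\tilde\chi\leq0}$ or $D=\set{\tilde\chi<0}$, then for every $x\in\partial D$
\[
x+c\rho\,(K-z(x))\subset\overline D,\qquad x-c\rho\,(K-z(x))\subset\overline{D^c}.
\]
\end{enumerate}
The positive constants $C$, $C_j$, $c$ depend only on $W$ and $j$.
\end{theorem}

Part (a) follows from a known type of resolvent estimate. The new content is (b)--(d). Some
hypothesis on $W$ is necessary for these, even if $C^\infty$ is weakened to Lipschitz. We give the
set of anisotropies the topology of locally uniform convergence, which makes it a Baire space.

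\begin{theorem}\label{th:generic}
Let $n\geq3$. There is a facet in $\Rn$ that, for every $W$ in a residual set of anisotropies, has
no $1$-approximation by a Lipschitz Cahn-Hoffman facet.
\end{theorem}

In \cite{GP18}, regular facets serve as test functions for the flow $V=f(\nu,\kappa_W)$ with
crystalline $W$. Here $V$ is the outer normal velocity and $\kappa_W=-\divo\nabla W(\nu)$. We remove
the crystalline assumption from this application. More generally, we treat the problem
\begin{equation}\label{pde}
u_t+F\big(x,t,\nabla u,\divo\nabla W(\nabla u)\big)=0\quad\text{in }\Rn\times(0,T),
\qquad u(\cdot,0)=u_0,
\end{equation}
under the following assumptions.
\begin{enumerate}
\item[(W)] $W:\Rn\to\R$ is convex and $W(p)\leq C(1+|p|^2)$ for some $C$.
\item[(F1)] $F=F(x,t,p,\lambda)$ is defined on $\Rn\times\R\times\Rn\times\R$ and is nonincreasing
in $\lambda$. It is bounded and uniformly continuous on every set on which $(p,\lambda)$ is bounded.
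\item[(F2)] $|F(x,t,p,\lambda)-F(y,t,p,\lambda)|\leq\omega\big(|x-y|(1+|p|)\big)$ for a modulus
$\omega$.
\end{enumerate}
For $F=F(p,\lambda)$, the last two conditions amount to continuity and monotonicity. Sub- and
supersolutions are bounded semicontinuous functions on $Q:=\Rn\times[0,T)$, defined in
Section~\ref{sec:notion}.

\begin{theorem}[Comparison principle]\label{th:comparison}
Assume \textup{(W), (F1), (F2)}. Let $u$ be a subsolution and $v$ a supersolution of \eqref{pde}
such that
\begin{equation}\label{initial-order}
\lim_{r\to0+}\sup\set{u(x,t)-v(y,s):|x-y|\leq r,\ t,s\leq r}\leq0.
\end{equation}
Then $u\leq v$ on $Q$.
\end{theorem}

\begin{theorem}[Well-posedness and stability]\label{th:wellposed}
Assume \textup{(W), (F1), (F2)}, and let $u_0$ be bounded and uniformly continuous. Then
\eqref{pde} has a unique solution $u$ with $u(\cdot,t)\to u_0$ uniformly as $t\to0+$. If
$W\in C^2(\Rn)$, it is the usual viscosity solution. If $W_m$ satisfy \textup{(W)} and $W_m\to W$
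locally uniformly, then the corresponding solutions converge to $u$ locally uniformly on $Q$.
\end{theorem}

The level set equation of $V=f(x,t,\nu,\kappa_W)$ is \eqref{pde} with
\begin{equation}\label{geometric}
F(x,t,p,\lambda)=|p|\,f(x,t,p/|p|,-\lambda),\qquad F(x,t,0,\lambda)=0.
\end{equation}

\begin{theorem}\label{th:flow}
Let $W$ be any anisotropy, and suppose that \eqref{geometric} satisfies \textup{(F1), (F2)}. Let
$E_0\subset\Rn$ be bounded and open. Then the sets $E_t:=\set{u(\cdot,t)<0}$, $t\geq0$, are bounded
and do not depend on the choice of the bounded uniformly continuous $u_0$ with $\set{u_0<0}=E_0$. If
$W$ is crystalline and $f=f(\nu,\kappa_W)$, this is the evolution constructed in \cite{GP18}.
\end{theorem}

This covers every continuous $f(\nu,\kappa)$ that is nondecreasing in $\kappa$. An example is
$V=|\kappa_W|^{\alpha-1}\kappa_W$, $\alpha>0$, when the Wulff shape is a circular cylinder. It also
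covers $V=f(\nu,\kappa_W+h(x,t))$ if in addition $f$ is uniformly Lipschitz in its second variable
and $h$ is bounded, uniformly continuous and uniformly Lipschitz in $x$.

\subsection{Formulation in terms of functions}
The subdifferential of the total variation energy $\int W(\nabla\psi)$ consists of the functions
$-\divo z$ for suitable Cahn-Hoffman vector fields $z$. It can be empty for smooth $\psi$, see
\cite[Section~1.1]{GP18}. We deduce Theorem~\ref{th:main} from the following density result.

\begin{theorem}\label{th:function}
Let $W$ be an anisotropy, $\varphi:\Rn\to\R$ a $1$-Lipschitz function and $\rho>0$. There is a
Lipschitz function $\psi$ with $|\psi-\varphi|\leq\rho$ that has a Cahn-Hoffman vector field $z$
with $|\divo z|\leq C/\rho$. If $W$ is crystalline, then $\psi$ and $z$ can be taken smooth, with
$|\nabla^{j+1}\psi|+|\nabla^jz|\leq C_j\rho^{-j}$ for $j\geq0$ and
\begin{equation}\label{strong}
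z(x)\in\partial W(\nabla\psi(y))\qquad\text{whenever }|x-y|\leq c\rho.
\end{equation}
The positive constants depend only on $W$ and $j$.
\end{theorem}

In the crystalline case the constants come from a compactness argument and are not explicit.

\subsection{Literature overview}
Sets with a Lipschitz Cahn-Hoffman vector field, called Lipschitz $\phi$-regular sets, are the
setting in which Bellettini, Novaga and Paolini \cite{BNP} computed the first variation of the
crystalline perimeter. Tangent Wulff shape conditions like (d) are used in \cite{BCCN}. For the
Euclidean norm, inserting a set with tangent balls on both sides is the geometric form of Ilmanen's
lemma, see \cite{FZ}. Regular facets were constructed for smooth anisotropies in \cite{GGP}, for
crystalline anisotropies with $n\leq2$ in \cite{GP16}, and in the $L^2$ sense in general in
\cite{GP18}. We know of no earlier approximation result with Lipschitz vector fields for general
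crystalline $W$ in dimensions $n\geq3$.

There are two theories of the flow with a nonsmooth anisotropy in higher dimensions, surveyed in
\cite{GP22}. Giga and Po\v z\'ar \cite{GP16,GP18,GP20} allow a nonlinear dependence on the
curvature, and a nonuniform force in \cite{GP20}, but they need $W$ to be crystalline. Chambolle,
Morini, Novaga and Ponsiglione \cite{CMP,CMNP1,CMNP2} allow every norm $W$, but they need a law
$V=M(\nu)(\kappa_W+h)$ with a convex mobility $M$. The recent work \cite{ADMS} also concerns a law
that is linear in the curvature. Theorem~\ref{th:flow} has neither restriction. It does not cover
forces that are only measurable in time, which \cite{CMNP1} does.

Several of our tools are borrowed. Estimating a resolvent by Wulff-type barriers, as we do for (a),
is familiar from \cite{CC,CMP}. The use of chains to build functions that are monotone along a
field of cones comes from Conley theory and the theory of time functions \cite{FS,BS}; what we add
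is the monotonicity along limits of chains in Proposition~\ref{pr:good}. Lemma~\ref{le:typical} is
in the spirit of Zamfirescu's work on typical convex surfaces \cite{Z}. Our comparison principle
combines semiconvex regularization \cite{J,CIL} with one-sided distributional inequalities for
$\divo z$ and the monotonicity of $\partial W$, as used in \cite{CMP}. The passage from viscosity
to distributional inequalities by Fatou's lemma is as in \cite{JJ}.

\subsection*{Outline}
Section~\ref{sec:function} proves Theorem~\ref{th:function}, and Section~\ref{sec:facet} derives
Theorem~\ref{th:main} from it. Section~\ref{sec:generic} proves Theorem~\ref{th:generic}.
Section~\ref{sec:flow} treats the flow and uses only Lemma~\ref{le:kernel} from the earlier
sections.

\section{Approximability of a Lipschitz function}\label{sec:function}

\subsection{General anisotropies}
For a convex function $W:\Rn\to\R$ and $\e>0$ we set
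\[
H(p):=W(p)-W(0)+\tfrac12|p|^2,\qquad k_\e(x):=\sup_{p\in\Rn}\big(x\cdot p-\e H(p)\big).
\]
For an anisotropy, $k_\e(x)=\dist(x,\e K)^2/(2\e)$.

\begin{lemma}\label{le:kernel}
The function $k_\e$ is convex and has the following properties.
\begin{enumerate}
\item[(i)] $\nabla k_\e$ is $\e^{-1}$-Lipschitz, and $\nabla k_\e(x)=p$ if and only if
$x\in\e(p+\partial W(p))$. Moreover, $\min k_\e=0$ and $\e|\nabla k_\e|^2\leq2k_\e$.
\item[(ii)] $k_\e(0)\leq C\e$, and $k_\e(x)\geq R|x|-C_R\e$ for every $R>0$.
\item[(iii)] If $W\in C^2$, then $k_\e\in C^2$ and
$0\leq\tr[\nabla^2W(\nabla k_\e)\nabla^2k_\e]\leq n/\e$.
\item[(iv)] If $W_m\to W$ locally uniformly, then the corresponding functions $k_\e$ converge
locally uniformly, and the constants in \textup{(ii)} can be chosen independent of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence of (i) is convex duality for the uniformly convex function $\e H$. If
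$x=\e(p+\xi)$ with $\xi\in\partial W(p)$, then
\[
k_\e(x)=\tfrac\e2|p|^2+\e\big(\xi\cdot p-W(p)+W(0)\big)\geq\tfrac\e2|p|^2,
\]
with equality when $p=0$. In (ii) take $C=-\min H$ and $C_R=\max_{|p|\leq R}H$. For (iii) note that
$\nabla^2k_\e=\e^{-1}(I+\nabla^2W(\nabla k_\e))^{-1}$. In (iv) we have
$H_m(p)\geq\frac12|p|^2-C|p|$ uniformly in $m$, so for bounded $x$ the suprema can be restricted to
a fixed ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:function} for general $W$]
Let $\eta_s$ be a standard even mollifier supported in the open ball $B_s$, and set
\begin{equation}\label{Wm}
W_m(p):=(W*\eta_{1/m})(p)+\frac{|p|^2}{2m}.
\end{equation}
Extend $\varphi$ from $[-m,m]^n$ by reflections to a periodic $1$-Lipschitz function $\varphi_m$.
The uniformly elliptic problem
\[
\psi_m-\e^2\divo z_m=\varphi_m,\qquad z_m:=\nabla W_m(\nabla\psi_m),
\]
has a periodic solution $\psi_m\in C^2$. It is $1$-Lipschitz by comparison with its translates.

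Let $k_\e$ correspond to $W_m$, and fix $x_0$. At a maximum point $x$ of $\psi_m-k_\e(\cdot-x_0)$,
Lemma~\ref{le:kernel}(iii) gives $\psi_m(x)\leq\varphi_m(x)+n\e$. Hence
\[
\psi_m(x_0)\leq\varphi_m(x_0)+|x-x_0|-k_\e(x-x_0)+k_\e(0)+n\e\leq\varphi_m(x_0)+C\e,
\]
with $C$ independent of $m$ and $\e$. Using $-k_\e(x_0-\cdot)$ in the same way, we obtain
$|\psi_m-\varphi_m|\leq C\e$, and so $|\divo z_m|\leq C/\e$. Take $\e=\rho/C$.

Along a subsequence, $\psi_m\to\psi$ locally uniformly, while $z_m\to z$ and $\divo z_m\to\divo z$
weakly-$*$ in $L^\infty$. Integration by parts shows that
$z_m\cdot\nabla\psi_m\to z\cdot\nabla\psi$ in distributions. Since
$z_m\cdot\nabla\psi_m\geq W_m(\nabla\psi_m)-W_m(0)\geq W(\nabla\psi_m)-o(1)$, lower semicontinuity
gives $z\cdot\nabla\psi\geq W(\nabla\psi)$ a.e. Also $z\in K$ a.e., because $\dist(z_m,K)\leq1/m$.
Thus $z\in\partial W(\nabla\psi)$ a.e.
\end{proof}

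\subsection{Functions in general position}
In the rest of this section $W$ is crystalline. We first replace $\varphi$ by a piecewise
polynomial function $u$ in general position. We then take the least majorant of $u$ that has the
monotonicity required by \eqref{strong}. The main task is to show that this majorant stays close
to $u$.

The sets $\partial W(p)$ are the finitely many faces of $K$, including $K$ itself, and
$\partial W(q)\subset\partial W(p)$ for $q$ near $p$. For a face $\Gamma$, let $Z_\Gamma$ be the
linear span of $\Gamma-\Gamma$, and let $\pi_\Gamma$ be the orthogonal projection onto
$Z_\Gamma^\perp$. Let $\mathcal C(\Gamma)$ be the convex cone generated by $\Gamma-K$. It is
generated by the finitely many vectors $\xi-\xi'$ with $\xi$ a vertex of $\Gamma$ and $\xi'$ a vertex
of $K$, so it is closed. If $\Gamma=\partial W(p)$, then $p\perp Z_\Gamma$, and there is $c_p>0$ such
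that
\begin{equation}\label{cone}
p\cdot v\geq c_p|\pi_\Gamma v|,\qquad v\in\mathcal C(\Gamma).
\end{equation}
By the triangle inequality it suffices to check this on the generators. There both sides vanish if
$\xi'\in\Gamma$, and the left-hand side is positive otherwise.

Let $b(x):=\prod_{i=1}^n(1-|x_i|)_+^2(1+2|x_i|)$. This function is $C^1$ and semialgebraic, it is
positive exactly on $(-1,1)^n$, and its integer translates sum to $1$. Let $\mathcal P$ be the
finite-dimensional space of families $P=(P_{[l]})$ of polynomials of degree at most $2n+1$, indexed
by $[l]\in\Z^n/2\Z^n$. For $a:\Z^n\to\Z$ we set
\[
u_{a,P}(x):=\sum_{l\in\Z^n}b(x-l)\big(a_l+P_{[l]}(x-l)\big).
\]

We use the following facts about semialgebraic sets \cite[Chapter~4, \S1 and Chapter~7, \S3]{vdD}.
An infinite set has dimension at least one. For a semialgebraic map, the points whose fibre has
dimension $j$ form a semialgebraic set, and its preimage has dimension larger by exactly $j$.
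Finally, every semialgebraic set is a finite union of $C^1$ cells.

\begin{lemma}\label{le:position}
For almost every $P\in\mathcal P$ and every $a$, the function $u=u_{a,P}$ has the following
property. The space $\Rn$ is a countable union of compact sets $M$, on each of which
$\partial W(\nabla u)$ equals a fixed face $\Gamma$ and
\begin{equation}\label{graph}
|x-y|\leq C_M|\pi_\Gamma(x-y)|,\qquad x,y\in M,
\end{equation}
for some $C_M>0$.
\end{lemma}

\begin{proof}
Fix $a$, a cube $O=l+(-1,1)^n$ with $l\in\Z^n$, and a face $\Gamma$. Let $d=\dim Z_\Gamma$. We
claim that for almost every $P$ all the sets
\begin{equation}\label{fibres}
\set{x\in O\cap(y+Z_\Gamma):\nabla u_{a,P}(x)\perp Z_\Gamma},\qquad y\in\Rn,
\end{equation}
are finite. We may assume $d\geq1$. Put $m=n+1$, and let $X$ be the set of $m$-tuples of distinct
points of $O$ whose differences lie in $Z_\Gamma$. Then $\dim X=n+(m-1)d$. Consider the
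semialgebraic set
\[
I:=\set{(P,x_1,\dots,x_m)\in\mathcal P\times X:\nabla u_{a,P}(x_i)\perp Z_\Gamma\text{ for all }i}.
\]
Changing $P_{[l]}$ alone adds to $u_{a,P}$ on $O$ the product of $b(\cdot-l)>0$ and an arbitrary
polynomial of degree at most $2n+1$. The polynomials $v\cdot(x-x_i)\prod_{j\neq i}|x-x_j|^2$,
$v\in\Rn$, show that the gradients at $x_1,\dots,x_m$ can be prescribed independently. So the fibres
of $I$ over $X$ have codimension $md$ in $\mathcal P$, and $\dim I=\dim\mathcal P+n-d$.

If one of the sets \eqref{fibres} is infinite, then the fibre of $I$ over $P$ has dimension at least
$m$. Such $P$ lie in a semialgebraic set of dimension at most $\dim I-m<\dim\mathcal P$. This proves
the claim. Only finitely many values of $a$ matter on $O$, so we have imposed only countably many
conditions. Almost every $P$ therefore works for all $a$, $O$ and $\Gamma$.

For such $P$, the projection $\pi_\Gamma$ has finite fibres on the semialgebraic set
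$\set{x\in O:\partial W(\nabla u(x))=\Gamma}$. Decompose this set into $C^1$ cells, in orthonormal
coordinates of which the last $d$ are along $Z_\Gamma$. As the fibres are finite, each cell is the
graph of a $C^1$ map over a cell in $Z_\Gamma^\perp$. It is thus a countable union of compact sets
that satisfy \eqref{graph}.
\end{proof}

We fix one such $P$, with $|P_{[l]}|\leq1$ on $[-1,1]^n$ for all $l$, and define
\[
\mathcal U:=\set{u_{a,P}:|a_l-a_{l'}|\leq|l-l'|+1\text{ for all }l,l'\in\Z^n}.
\]
This family is invariant under translations by $2\Z^n$. Up to additive constants, its members have
only \emph{finitely many} restrictions to any bounded set. In particular they have a common
Lipschitz constant $L$. For a $1$-Lipschitz function $\varphi$, the choice
$a_l=\lfloor\varphi(l)\rfloor$ gives $u\in\mathcal U$ with
\begin{equation}\label{u-close}
|u-\varphi|\leq\sqrt n+2.
\end{equation}

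\subsection{Monotonicity along chains}
Fix $u\in\mathcal U$. An \emph{$\e$-chain} is a finite sequence $x_0,\dots,x_N$, $N\geq0$, such that
for each $i\geq1$ there is a point $w_i$ with
\[
x_{i-1},x_i\in B_\e(w_i),\qquad x_i-x_{i-1}\in\mathcal C\big(\partial W(\nabla u(w_i))\big).
\]
The balls are open, and there is no bound on the total length of a chain. We call it a
\emph{$d$-exit chain} if $|x_i-x_0|<d$ for $i<N$ and $|x_N-x_0|\geq d$. Every chain splits into
consecutive $d$-exit chains and a final piece whose endpoints are at distance less than $d$.

For a compact set $D$, we write $x\to_Dy$ if there are $\e_j$-chains in $D$, with $\e_j\to0$, whose
first points converge to $x$ and whose last points converge to $y$. We say that $D$ is
\emph{ordered} if
\[
x\to_Dy\text{ and }x\neq y\quad\text{imply}\quad u(x)<u(y).
\]
Compact subsets of ordered sets are ordered. A point is \emph{good} if it has an ordered compact
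neighborhood. The good points form an open set.

\begin{lemma}\label{le:local}
Let $D$ be a compact set of good points. For every sufficiently small $d>0$ there is $\e>0$ such that
$u(x_N)\geq u(x_0)+\e$ for every $d$-exit $\e$-chain with $x_0\in D$. Moreover, $D$ is ordered.
\end{lemma}

\begin{proof}
By compactness, the balls $\overline B_{2d}(x)$, $x\in D$, are all ordered when $d$ is small. Suppose
that the first assertion fails for such a $d$. Letting $\e\to0$ along a subsequence, we find
$x\in D$ and $y$ with $x\to_{\overline B_{2d}(x)}y$, $|x-y|=d$ and $u(y)\leq u(x)$. This is a
contradiction.

Now let $x\to_Dy$. Splitting the chains gives $u(y)\geq u(x)-Ld$ for all small $d$, so
$u(y)\geq u(x)$. If $x\neq y$, fix a small $d<|x-y|$, and let $x'$ be a limit point of the ends of
the first $d$-exit chains. Then $x'\to_Dy$, and so $u(x)+\e\leq u(x')\leq u(y)$.
\end{proof}

\begin{proposition}\label{pr:good}
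Every point of $\Rn$ is good.
\end{proposition}

\begin{proof}
Suppose that the closed set $\Sigma$ of points that are not good is nonempty. By Baire's theorem,
there are a set $M$ from Lemma~\ref{le:position} and a closed ball $B$, centered at some
$x^*\in\Sigma$, such that $\Sigma':=\Sigma\cap B\subset M$. Let $p=\nabla u(x^*)$,
$\Gamma=\partial W(p)$ and $\gamma=c_p/(2C_M)$. We shrink $B$ so that $|\nabla u-p|\leq\gamma$ and
$\partial W(\nabla u)\subset\Gamma$ in a neighborhood of $B$. For small $\e$, all increments of
$\e$-chains in $B$ then lie in $\mathcal C(\Gamma)$. Hence
\begin{equation}\label{in-cone}
x\to_By\quad\text{implies}\quad y-x\in\mathcal C(\Gamma).
\end{equation}
Also, \eqref{cone} and \eqref{graph} give
\begin{equation}\label{on-stratum}
u(y)-u(x)\geq p\cdot(y-x)-\gamma|y-x|\geq\gamma|y-x|
\qquad\text{if }x,y\in\Sigma',\ y-x\in\mathcal C(\Gamma).
\end{equation}
We show that $B$ is ordered, which contradicts $x^*\in\Sigma$.

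\emph{Step 1: $x\to_By$ implies $u(x)\leq u(y)$.} Take chains that realize $x\to_By$. For $s>0$ the
set $D_s:=\set{w\in B:\dist(w,\Sigma')\geq s/2}$ is ordered by Lemma~\ref{le:local}. If for some $s$
infinitely many of the chains lie in $D_s$, we are done.

Otherwise, fix $s$. For large $j$, let $x_j^s$ and $y_j^s$ be the first and the last point of the
$j$-th chain at distance at most $s$ from $\Sigma'$. Once $2\e_j\leq s/2$, the part of the chain up
to $x_j^s$ is either a single point or lies in $D_s$. The same holds for the part from $y_j^s$ on.
Passing to a subsequence and using \eqref{in-cone}, we obtain points $x^s,y^s$ within distance $s$ of
$\Sigma'$ such that
\[
u(x)\leq u(x^s),\qquad y^s-x^s\in\mathcal C(\Gamma),\qquad u(y^s)\leq u(y).
\]
As $s\to0$ along a subsequence, these points converge to points of $\Sigma'$ with the same three
properties. Then \eqref{on-stratum} yields $u(x)\leq u(y)$.

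\emph{Step 2: the inequality is strict if $x\neq y$.} For $x,y\in\Sigma'$ this follows from
\eqref{in-cone} and \eqref{on-stratum}. If $x\notin\Sigma'$, choose $d<|x-y|$ so that
$B':=\overline B_{2d}(x)$ is ordered. The first $d$-exit chains produce a point $x'\neq x$ with
$x\to_{B'}x'$ and $x'\to_By$. By Step~1, $u(x)<u(x')\leq u(y)$. If $y\notin\Sigma'$, we cut the
chains from the other end in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:function} for crystalline $W$]
By the scaling $\varphi\mapsto s\varphi(\cdot/s)$, it suffices to treat $\rho=\sqrt n+4$.

By Proposition~\ref{pr:good}, Lemma~\ref{le:local} applies to $D=[0,2]^n$ for each
$u\in\mathcal U$. When $d,\e\leq1$, its first assertion involves only the restriction of $u$ to
$[-4,6]^n$, modulo constants. There are finitely many such restrictions, and $\mathcal U$ is
invariant under $2\Z^n$. So there are $d\leq\min(1,1/L)$ and $\e\leq1$, depending only on $W$, such
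that $u(x_N)\geq u(x_0)$ for all $u\in\mathcal U$ and all their $d$-exit $\e$-chains. By splitting,
\begin{equation}\label{chain-bound}
u(x_N)\geq u(x_0)-1\qquad\text{for every $\e$-chain.}
\end{equation}

Choose $u$ as in \eqref{u-close}, and define
\[
v(x):=\sup\set{u(x_0):x_0,\dots,x_N\text{ is an $\e$-chain with }x_N=x}.
\]
By \eqref{chain-bound}, $u\leq v\leq u+1$. A sufficiently small translate of an $\e$-chain is an
$\e$-chain with the same points $w_i$. Therefore $v$ is lower semicontinuous, and in particular
measurable. Appending one step to a chain shows that
\[
v(x)\leq v(y)\qquad\text{if }x,y\in B_\e(w)\text{ and }y-x\in\mathcal C\big(\partial W(\nabla u(w))\big).
\]
Set $\psi:=v*\eta_{\e/4}$. If $|y-w|<\e/2$, it follows that $\nabla\psi(y)\cdot(\xi-\xi')\geq0$ for
all $\xi\in\partial W(\nabla u(w))$ and $\xi'\in K$. In other words,
\[
\partial W(\nabla u(w))\subset\partial W(\nabla\psi(y))\qquad\text{if }|y-w|<\e/2.
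\]
Let $\xi(w)$ be the first vertex of $K$, in a fixed enumeration, that belongs to
$\partial W(\nabla u(w))$. Set $z:=\xi*\eta_{\e/4}$. Since $\partial W(\nabla\psi(y))$ is closed and
convex, it contains $z(x)$ whenever $|x-y|\leq\e/4$. This is \eqref{strong}.

The derivative bounds hold because $\xi$ is bounded and $\psi=u*\eta_{\e/4}+(v-u)*\eta_{\e/4}$, with
$|\nabla u|\leq L$ and $|v-u|\leq1$. Finally, $|v-\varphi|\leq\sqrt n+3$ gives
$|\psi-\varphi|\leq\sqrt n+4$.
\end{proof}

\section{Construction of a smooth Cahn-Hoffman facet}\label{sec:facet}

We now prove Theorem~\ref{th:main}. Write $\chi^\rho(x):=\sup_{|y-x|\leq\rho}\chi(y)$ and
\[
\varphi(x):=\sup_{y\in\Rn}\big(\tfrac\rho2\chi(y)-|x-y|\big).
\]
This function is $1$-Lipschitz. Points $y$ with $|y-x|>\rho$ do not contribute to the supremum, so
$\frac\rho2\chi\leq\varphi\leq\frac\rho2\chi^\rho$. Theorem~\ref{th:function}, with $\rho/8$ in place
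of $\rho$, gives a function $\psi_0$ and a vector field $z$. We have
\begin{equation}\label{sandwich}
\tfrac\rho2\chi-\tfrac\rho8\leq\psi_0\leq\tfrac\rho2\chi^\rho+\tfrac\rho8.
\end{equation}

Fix $s\in(\frac\rho8,\frac{3\rho}8)$. In the crystalline case, we use Sard's theorem to choose it so
that $\pm s$ are regular values of $\psi_0$. Let $\theta$ be a smooth, nondecreasing Lipschitz
function that vanishes exactly on $[-s,s]$, and set
\[
\psi:=\theta\circ\psi_0,\qquad\tilde\chi:=\sign\psi,\qquad G:=\set{|\psi_0|\leq s}.
\]
By \eqref{sandwich}, $\chi\leq\tilde\chi\leq\chi^\rho$. If $\dist(x,A)>\rho$, then
$\chi(x)=\chi^\rho(x)\neq0$. Hence $G$ is compact and $(G,\tilde\chi)$ is a $\rho$-approximation.
Since $\nabla\psi$ is a nonnegative multiple of $\nabla\psi_0$, we have
$z\in\partial W(\nabla\psi_0)\subset\partial W(\nabla\psi)$ a.e. This proves (a) and (b).

In the crystalline case, $\partial\set{\tilde\chi=\pm1}=\set{\psi_0=\pm s}$ is a smooth hypersurface
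on which $\nu=\pm\nabla\psi_0/|\nabla\psi_0|$. This gives (c). For (d), let $\xi\in K$. By
\eqref{strong}, $\nabla\psi_0\cdot(\xi-z(x))\leq0$ on the ball of radius $c\rho/8$ about $x$.
Therefore
\[
\psi_0\big(x+r(\xi-z(x))\big)\leq\psi_0(x)\leq\psi_0\big(x-r(\xi-z(x))\big),
\qquad r:=\frac{c\rho}{8\operatorname{diam}K}.
\]
As $\overline D=\set{\psi_0\leq\pm s}$ and $\overline{D^c}=\set{\psi_0\geq\pm s}$, this is (d).
\qed

\section{Non-approximability for a generic anisotropy}\label{sec:generic}

Let $n\geq3$. We identify the anisotropies with the space $\mathcal K$ of convex bodies that contain
$0$ in their interior, with the Hausdorff metric. We show that for a typical $K$, a Lipschitz
Cahn-Hoffman vector field rules out saddle points of height functions in a dense set of downward
directions. A bent tube cannot be approximated by such sets.

For $K\in\mathcal K$, let $D_K\subset\R^{n-1}$ be the interior of the projection of $K$ along $e_n$,
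and let $g_K(y):=\min\set{t:(y,t)\in K}$. If $K_m\to K$, then
$(1-o(1))K\subset K_m\subset(1+o(1))K$. Hence $|D_{K_m}|\to|D_K|$, and $g_{K_m}\to g_K$ locally
uniformly in $D_K$. Let $\mathcal S$ be the set of symmetric positive definite matrices of order
$n-1$ with rational entries.

\begin{lemma}\label{le:typical}
Every $K$ in a residual subset of $\mathcal K$ is strictly convex, has $C^1$ boundary, and has the
following property. For almost every $y\in D_K$ and every $S\in\mathcal S$, there are $r_j\to0+$ and
$t_j>0$ such that
\begin{equation}\label{blowup}
t_j\big(\nabla g_K(y+r_jw)-\nabla g_K(y)\big)\to Sw\qquad\text{locally uniformly for }|w|<1.
\end{equation}
\end{lemma}

\begin{proof}
Strictly convex bodies with $C^1$ boundary form a residual set by Klee's theorem, see
\cite[Section~2.7]{Sch}.

Let $A_j(K,S)$ be the set of $y$ for which there are $r\in(0,1/j)$, $h>0$ and an affine function
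$\ell$ such that $\overline B_r(y)\subset D_K$ and
\[
\max_{|w|\leq1}\big|h\,g_K(y+rw)-\ell(w)-\tfrac12Sw\cdot w\big|<1/j.
\]
This condition is open in $(K,y)$. By Fatou's lemma, $K\mapsto|A_j(K,S)|$ is lower semicontinuous,
and so the sets $\mathcal O_{i,j,S}:=\set{K:|D_K\setminus A_j(K,S)|<1/i}$ are open.

They are also dense. Indeed, every polytope $P\in\mathcal K$ is the limit as $\e\to0+$ of the convex
bodies
\[
K_\e:=\set{(y,t)\in P:t\geq g_P(y)+\e Sy\cdot y}.
\]
On $D_{K_\e}$ we have $g_{K_\e}(y)=g_P(y)+\e Sy\cdot y$, and $g_P$ is affine near almost every point.
So $A_j(K_\e,S)$ has full measure in $D_{K_\e}$.

If $K$ belongs to all the $\mathcal O_{i,j,S}$, then almost every $y\in D_K$ belongs to all the
$A_j(K,S)$. When differentiable convex functions converge to a differentiable one, their gradients
converge locally uniformly. Subtracting the gradients at $w=0$ gives \eqref{blowup}.
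\end{proof}

We fix such a $K$, with outer normal $\nu_K$, and write $g=g_K$. Let $(G,\tilde\chi)$ be a Lipschitz
Cahn-Hoffman facet with $\tilde\chi\geq0$, and let $\psi$ and $z$ be as in the definition.

\begin{lemma}\label{le:extrema}
The set $G$ has $C^1$ boundary and lies locally on one side of it. For almost every $y\in D_K$, the
vector $p=\nu_K(y,g(y))$ has the following property: every point of $\partial G$ with outer normal
$p$ is a strict local extremum of $x\mapsto x\cdot p$ on $\partial G$.
\end{lemma}

\begin{proof}
Almost everywhere, either $\nabla\psi=0$, or $z\in\partial K$ and $\nabla\psi$ is a positive multiple
of $\nu_K(z)$. Let $x\in\partial G$. As $\psi$ is not constant near $x$, we have $z(x)\in\partial K$.
Given $\delta>0$, continuity of $z$ and $\nu_K$ yields a ball about $x$ in which $\psi$ is
nondecreasing along every unit vector $e$ with $e\cdot\nu_K(z(x))\geq\delta$. So near $x$ the set
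$G=\set{\psi\leq0}$ is the subgraph, in the direction $\nu_K(z(x))$, of a function with Lipschitz
constant $O(\delta)$. Since $x$ and $\delta$ are arbitrary, $\partial G$ is $C^1$ with outer normal
$\nu=\nu_K(z)$.

Cover $\set{x\in\partial G:\nu\cdot e_n<0}$ by countably many graphs $x_n=v(x')$ of Lipschitz $C^1$
functions. On each of them, let $\zeta(x')$ consist of the first $n-1$ components of $z(x',v(x'))$.
Then $\zeta$ is a Lipschitz map into $D_K$, and $\nu=\nu_K(z)$ reads
\[
\nabla v=\nabla g\circ\zeta.
\]
By Rademacher's theorem and the area formula, almost every $y$ is such that each of these maps
$\zeta$ has an invertible derivative at every point of $\zeta^{-1}(y)$. Fix such a $y$ for which
\eqref{blowup} also holds. By strict convexity, the points with $\nu=p$ are those with $\zeta=y$.

Let $\zeta(x')=y$, let $J$ be the derivative of $\zeta$ at $x'$, and set
$\tilde v(w):=v(x'+w)-v(x')-\nabla g(y)\cdot w$. Given $S\in\mathcal S$, consider the functions
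$v_j(w):=t_jr_j^{-1}\tilde v(r_jw)$. By \eqref{blowup},
\[
\nabla v_j(w)=t_j\big(\nabla g(y+r_jJw+o(r_j))-\nabla g(y)\big)\to SJw
\]
uniformly in a small ball about $0$. A uniform limit of gradients is a gradient, so $SJ$ is
symmetric. This holds for all $S\in\mathcal S$. Thus $J$ is symmetric and commutes with all symmetric
matrices, and so $J=\alpha I$ with $\alpha\neq0$.

For $S=I$ we get $v_j\to\frac\alpha2|w|^2$. Hence $\alpha\tilde v>0$ on a sequence of spheres
shrinking to $0$. Moreover, $0$ is an isolated critical point of $\tilde v$, because $\nabla g$ is
injective and $J$ is invertible. The minimum of $\alpha\tilde v$ over a small ball bounded by one of
these spheres is therefore attained only at $0$. Since $x\cdot p$ on the graph is a negative multiple
of $\tilde v$ plus a constant, the lemma follows.
\end{proof}

\begin{lemma}\label{le:pass}
Let $p$ be as in Lemma~\ref{le:extrema}, and let $h(x):=x\cdot p$. If $a$ and $b$ lie in one
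component of $G$, then they lie in one component of $G\cap\set{h\geq\min(h(a),h(b))}$.
\end{lemma}

\begin{proof}
Let $t$ be the supremum of the levels $s$ for which $a$ and $b$ lie in one component of
$G\cap\set{h\geq s}$. These components are nested, compact and connected. Their intersection $C$ is
thus a connected subset of $G\cap\set{h\geq t}$ that contains $a$ and $b$. Suppose that
$t<\min(h(a),h(b))$, and let $G^+:=G\cap\set{h>t}$.

We claim that each $x\in C$ lies in $\overline{G^+}$ and has a neighborhood that meets only one path
component of $G^+$. This is clear if $h(x)>t$ or if $x$ is interior to $G$. So let $x\in\partial G$
and $h(x)=t$.

If $\nu(x)\neq p$, then $e:=p-\nu(x)$ satisfies $e\cdot p>0>e\cdot\nu(x)$. For all small $\sigma>0$
the point $x+\sigma e$ is interior to $G^+$. Fix such a $\sigma$. Every point of $G^+$ close to $x$
is joined to a small ball about $x+\sigma e$ by a segment in $G^+$ parallel to $e$. This proves the
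claim in this case.

If $\nu(x)=p$, then $x$ is a strict local extremum of $h$ on $\partial G$. A maximum would be an
isolated point of $G\cap\set{h\geq t}$, which is impossible for a point of $C$. At a minimum, $G^+$ is
locally of the form $\set{(w,s):0<|w|<r,\ 0<s\leq\phi(w)}$, where $\phi$ is continuous and positive
for $w\neq0$. This set has $x$ in its closure, and it is path connected because $n-1\geq2$. The claim
is proved.

The path component of $G^+$ assigned to $x$ in this way is locally constant on $C$, and hence
constant. So $a$ and $b$ are joined by a path in $G^+$, contrary to the definition of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
Let $\Lambda$ be the union of the segments from $0$ to $a=-4e_1-4e_n$ and from $0$ to $b=4e_1-4e_n$.
Let $A:=\set{x:\dist(x,\Lambda)\leq1}$, with $\chi=1$ on $A^c$. Let $K$ be as in
Lemma~\ref{le:typical}, and suppose that $(G,\tilde\chi)$ is a Lipschitz Cahn-Hoffman
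$1$-approximation. Then $\tilde\chi\geq0$ and $\Lambda\subset G\subset A$.

The map $y\mapsto\nu_K(y,g(y))$ is continuous on $D_K$ and attains the value $-e_n$. We can therefore
choose $p$ in Lemma~\ref{le:extrema} so that $h(a),h(b)>3$. By Lemma~\ref{le:pass}, the set
$A\cap\set{h>3}$ meets the hyperplane $\set{x_1=0}$. But $|x|\leq1+\sqrt2<3$ on $A\cap\set{x_1=0}$, a
contradiction.
\end{proof}

\section{Level set curvature flow for an arbitrary anisotropy}\label{sec:flow}

We assume (W), (F1) and (F2) throughout this section. Instead of testing a solution by regular
facets, we ask for a Cahn-Hoffman vector field on its sup- and inf-convolutions. Near a contact set
the two convolutions have almost equal gradients. The equation then orders the two divergences
pointwise, whatever the nonlinearity is, and this contradicts the monotonicity of $\partial W$.

\subsection{The notion of solutions}\label{sec:notion}
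For a bounded upper semicontinuous function $u$ on $Q$ and $0<\tau\leq\e\leq1$, we set
\[
\hat u(x,t):=\sup_{(y,s)\in Q}\Big[u(y,s)-k_\e(y-x)-\frac{(s-t)^2}{2\tau}\Big].
\]
Let $|u|\leq M$, $c>2\sqrt M$ and $Q_\tau:=\Rn\times(c\sqrt\tau,T-c\sqrt\tau)$. Lemma~\ref{le:kernel}
has the following consequences. We have $|\hat u|\leq M$, and
$\hat u+\frac{|x|^2}{2\e}+\frac{t^2}{2\tau}$ is convex. The supremum can be restricted to points
within a distance $r_\e$ of $(x,t)$, where $r_\e\to0$ as $\e\to0$, independently of $\tau$. For
$(x,t)\in Q_\tau$ it is attained at some $(y,s)\in\Rn\times(0,T)$. If $\hat u$ is differentiable at
such an $(x,t)$, then
\begin{equation}\label{conv}
\begin{gathered}
\nabla\hat u=\nabla k_\e(y-x),\qquad\tau\hat u_t=s-t,\\
\e|\nabla\hat u|^2\leq2k_\e(y-x)\leq4M,\qquad\tau|\hat u_t|\leq2\sqrt{M\tau}.
\end{gathered}
\end{equation}
The symbols $\nabla$ and $\divo$ refer to the space variable only.

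\begin{definition}\label{de:solution}
A bounded upper semicontinuous function $u$ on $Q$ is a \emph{subsolution} of \eqref{pde} if, for
some $c>0$ and all $0<\tau\leq\e\leq1$, there are $z\in L^\infty(Q_\tau;\Rn)$ and
$\lambda\in L^1_{\rm loc}(Q_\tau)$ such that:
\begin{enumerate}
\item[(i)] $z\in\partial W(\nabla\hat u)$ a.e., and $\divo z\geq\lambda\geq-n/\e$ in the sense of
distributions;
\item[(ii)] for a.e.\ $(x,t)\in Q_\tau$ there is $y\in x+\e(\nabla\hat u+\partial W(\nabla\hat u))$
with
\[
\hat u_t+F(y,t+\tau\hat u_t,\nabla\hat u,\lambda)\leq0.
\]
\end{enumerate}
A function $v$ is a \emph{supersolution} if $-v$ is a subsolution for the data $W(-p)$ and
$-F(x,t,-p,-\lambda)$. A \emph{solution} is a function that is both.
\end{definition}

The constant $c$ can always be increased. For a supersolution $v$, the definition concerns
\[
\check v(x,t):=\inf_{(y,s)\in Q}\Big[v(y,s)+k_\e(x-y)+\frac{(s-t)^2}{2\tau}\Big].
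\]
It provides $z'\in\partial W(\nabla\check v)$ and $\lambda'$ such that
$\divo z'\leq\lambda'\leq n/\e$ and, almost everywhere,
\[
\check v_t+F(y',t-\tau\check v_t,\nabla\check v,\lambda')\geq0
\quad\text{for some }y'\in x-\e(\nabla\check v+\partial W(\nabla\check v)).
\]

\subsection{Comparison principle}
We prove a slightly more general statement, which we need for Theorem~\ref{th:flow}.
Theorem~\ref{th:comparison} is the case $\theta(s)=s$.

\begin{proposition}\label{pr:comparison}
Let $\theta\in C^2(\R)$ with $\theta'>0$. Assume either that $\theta(s)=s$, or that $W$ is an
anisotropy and $F$ has the form \eqref{geometric}. Let $u$ be a subsolution and $v$ a supersolution.
If $\theta(u)$ and $v$ satisfy \eqref{initial-order}, then $\theta(u)\leq v$ on $Q$.
\end{proposition}

\begin{proof}
Let $|u|,|v|\leq M$, and suppose that $\theta(u)>v$ at some $(x_0,t_0)\in Q$. Fix $t_2\in(t_0,T)$.
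Choose $\mu>0$ and a smooth function $\beta\geq0$ on $[0,T]$ such that $\beta'\geq\mu$,
$\beta(t_0)<(\theta(u)-v)(x_0,t_0)$, and $\beta\geq\theta(M)+M$ on $[t_2,T]$. Define
\[
m(r):=\sup\set{\theta(u(Y))-v(Y')-\beta(t):X=(x,t),Y,Y'\in Q,\ |Y-X|,|Y'-X|\leq r},
\]
and let $m_0:=\lim_{r\to0+}m(r)>0$. We will choose $\e$, then $\tau\leq\e$, and then $\delta\leq\e$.
Set
\[
w:=\theta(\hat u)-\check v-\beta,\qquad N:=\big\{w>\sup\nolimits_Qw-\delta\big\},\qquad
p:=\nabla(\theta(\hat u)),\qquad q:=\nabla\check v.
\]
Under either assumption on $\theta$, we have $z\in\partial W(p)$, and multiplication of
Definition~\ref{de:solution}(ii) by $\theta'(\hat u)$ gives
$\partial_t\theta(\hat u)+F(y,t+\tau\hat u_t,p,\lambda)\leq0$.

\emph{Step 1: choice of $\e$.} Since $k_\e$ is continuous and $k_\e(0)\leq C\e$, we have
$\sup_Qw\geq m_0-C\e$. By \eqref{initial-order} and $r_\e\to0$, there is $t_1>0$ such that
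$w\leq m_0/2$ for $t\leq t_1$ and all small $\e$. Also $w\leq0$ for $t\geq t_2$. So for small $\e$
the set $N$ is open and
\[
N\subset\Rn\times[t_1,t_2]\subset Q_\tau.
\]
Let $\alpha_0:=\min(1,\min_{[-M,M]}\theta')$. Evaluating $\hat u$ and $\check v$ at their optimal
points and using \eqref{conv}, we get
\[
m_0-C\e-\delta\leq w\leq m(r_\e)-\tfrac12\alpha_0\e\big(|\nabla\hat u|^2+|\nabla\check v|^2\big)
\qquad\text{a.e.\ in }N.
\]
Thus $\e(|\nabla\hat u|^2+|\nabla\check v|^2)\to0$ in $L^\infty(N)$ as $\e\to0$, uniformly in $\tau$
and $\delta$.

By (W), the subgradients of $W$ grow at most linearly. The points $y$ and $y'$ in the definition
therefore satisfy
\[
|y-x|(1+|p|)+|y'-x|(1+|q|)\leq C\e\big(1+|\nabla\hat u|^2+|\nabla\check v|^2\big).
\]
By (F2) we can fix $\e$ so small that, for all $\tau,\delta\leq\e$ and a.e.\ in $N$,
\begin{equation}\label{two-ineq}
\partial_t\theta(\hat u)+F(x,s,p,\lambda)\leq\frac\mu8,\qquad
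\check v_t+F(x,s',q,\lambda')\geq-\frac\mu8.
\end{equation}
Here $s=t+\tau\hat u_t$ and $s'=t-\tau\check v_t$, so that $|s-s'|\leq4\sqrt{M\tau}$.

\emph{Step 2: choice of $\tau$ and $\delta$.} By \eqref{conv}, $|p|,|q|\leq R$ with $R$ independent
of $\tau$. Consider $F$ on the set where the gradient is bounded by $R$ and the last variable is
bounded by $n/\e+1$. By (F1) there is $\gamma\in(0,1)$ such that $F$ changes there by at most
$\mu/4$ when each of its last three arguments changes by at most $\gamma$. Fix $\tau$ with
$4\sqrt{M\tau}\leq\gamma$.

The function $w$ is now Lipschitz and semiconvex on $Q_\tau$. At a point $X\in N$ where it is
differentiable, its space-time gradient $Dw$ satisfies
\[
\delta>w(X+h)-w(X)\geq Dw(X)\cdot h-C|h|^2
\]
for all $h$ in a fixed ball about $0$. Taking $|h|=\sqrt\delta$ gives $|Dw|\leq(1+C)\sqrt\delta$. We
fix $\delta$ so that $|Dw|\leq\min(\gamma,\mu/4)$ a.e.\ in $N$. Then $|p-q|\leq\gamma$ and
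$\partial_t\theta(\hat u)-\check v_t\geq3\mu/4$, and \eqref{two-ineq} yields
\begin{equation}\label{gap}
F(x,s',q,\lambda')-F(x,s,p,\lambda)\geq\mu/2\qquad\text{a.e.\ in }N.
\end{equation}

At a point where $\lambda\leq\lambda'+\gamma$, the bounds $\lambda\geq-n/\e$ and $\lambda'\leq n/\e$
show that $|\lambda'|$ and $|\lambda'+\gamma|$ are at most $n/\e+1$. There
\[
F(x,s,p,\lambda)\geq F(x,s,p,\lambda'+\gamma)\geq F(x,s',q,\lambda')-\mu/4,
\]
contrary to \eqref{gap}. Hence $\lambda-\lambda'\geq\gamma$ a.e.\ in $N$, and so
$\divo(z-z')\geq\gamma$ in $\mathcal D'(N)$.

\emph{Step 3: integration by parts.} For $\alpha>0$ let
$\phi:=(w-\sup_Qw+\delta/2)_+\,e^{-\alpha|x|}$. This Lipschitz function is supported in $N$ and is not
identically zero. Both $\phi$ and $\nabla\phi$ are integrable, so by truncation and mollification it
is an admissible test function. The monotonicity of $\partial W$ gives
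$(z-z')\cdot\nabla w=(z-z')\cdot(p-q)\geq0$. Therefore
\[
\gamma\int\phi\leq-\int(z-z')\cdot\nabla\phi\leq\alpha\|z-z'\|_{L^\infty}\int\phi.
\]
This is a contradiction for small $\alpha$.
\end{proof}

\subsection{Stability and existence of solutions}
If $W\in C^2(\Rn)$, then \eqref{pde} is the continuous degenerate parabolic equation
\begin{equation}\label{regular}
u_t+F\big(x,t,\nabla u,\tr[\nabla^2W(\nabla u)\nabla^2u]\big)=0.
\end{equation}
Viscosity solutions of \eqref{regular} are understood in the usual sense \cite{CIL}.

\subsubsection{Stability}
We say that functions $u_m$ \emph{hypo-converge} to $u$ on $Q$ if, for every $X\in Q$,
$\limsup u_m(X_m)\leq u(X)$ for every sequence $X_m\to X$, and $u_m(X_m)\to u(X)$ for some such
sequence. This is $\Gamma$-convergence of $-u_m$. The limit is upper semicontinuous, and every
sequence has a hypo-convergent subsequence \cite[Theorem~8.5]{DM}.

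\begin{lemma}\label{le:stability}
Let $W_m\in C^2(\Rn)$ be convex, with $W_m\to W$ locally uniformly. Let $u_m$ be upper semicontinuous
viscosity subsolutions of \eqref{regular} for $W_m$, with $|u_m|\leq M$. If $u_m$ hypo-converge to
$u$, then $u$ is a subsolution of \eqref{pde}. In particular, if $W\in C^2(\Rn)$, every bounded upper
semicontinuous viscosity subsolution is a subsolution in the sense of Definition~\ref{de:solution}.
\end{lemma}

\begin{proof}
Fix $c>2\sqrt M$, $\e$ and $\tau$. Let $\hat u_m$ be formed with the kernel $k_{\e,m}$ of $W_m$. By
Alexandrov's theorem, $\hat u_m$ is twice differentiable at almost every $X=(x,t)\in Q_\tau$. At such
points we set
\[
z_m:=\nabla W_m(\nabla\hat u_m),\qquad
\lambda_m:=\tr[\nabla^2W_m(\nabla\hat u_m)\nabla^2\hat u_m].
\]
Let $Y=(y,s)$ be optimal for $X$. Then $u_m(Y+h)-u_m(Y)\leq\hat u_m(X+h)-\hat u_m(X)$ for small $h$.
So the second order jet of $\hat u_m$ at $X$ is a superjet of $u_m$ at $Y$. By \eqref{conv} and
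Lemma~\ref{le:kernel}(i),
\begin{equation}\label{m-ineq}
\partial_t\hat u_m+F\big(x+\e(\nabla\hat u_m+z_m),\,t+\tau\partial_t\hat u_m,\,\nabla\hat u_m,\,
\lambda_m\big)\leq0.
\end{equation}
Up to a constant, $-k_{\e,m}(y-\cdot)$ touches $\hat u_m(\cdot,t)$ from below at $x$.
Lemma~\ref{le:kernel}(iii) therefore gives $\lambda_m\geq-n/\e$.

For the mollifications $U_\sigma$ of $\hat u_m$ we have
\[
\divo\nabla W_m(\nabla U_\sigma)=\tr[\nabla^2W_m(\nabla U_\sigma)\nabla^2U_\sigma].
\]
The right-hand side is bounded below uniformly in $\sigma$, since $\nabla U_\sigma$ is bounded and
$\nabla^2U_\sigma\geq-I/\e$. It converges a.e.\ to $\lambda_m$ as $\sigma\to0$. By Fatou's lemma,
$\lambda_m\in L^1_{\rm loc}$ and $\divo z_m\geq\lambda_m$.

We now let $m\to\infty$. For fixed $X$, the optimal points stay in a compact subset of
$\Rn\times(0,T)$. Hypo-convergence and Lemma~\ref{le:kernel}(iv) then give $\hat u_m\to\hat u$ on
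$Q_\tau$. By uniform semiconvexity, the space-time gradients converge a.e. The $z_m$ are uniformly
bounded, so a subsequence converges weakly-$*$ to some $z$. We pass to the limit in
\[
W_m(q)\geq W_m(\nabla\hat u_m)+z_m\cdot(q-\nabla\hat u_m),\qquad q\in\mathbb Q^n,
\]
and find $z\in\partial W(\nabla\hat u)$ a.e.

Let $\lambda:=\liminf\lambda_m\geq-n/\e$, taken pointwise along this subsequence. Fatou's lemma gives
$\lambda\in L^1_{\rm loc}$ and $\divo z\geq\lambda$. At almost every point we can choose a further
subsequence along which $\lambda_m\to\lambda$ and $z_m$ converges to an element of
$\partial W(\nabla\hat u)$. The limit of \eqref{m-ineq} is Definition~\ref{de:solution}(ii).

For the last assertion, take a constant sequence.
\end{proof}

The corresponding statement for supersolutions follows by symmetry.

\subsubsection{Existence}
\begin{proof}[Proof of Theorem~\ref{th:wellposed}]
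Uniqueness follows from Theorem~\ref{th:comparison}. Let $W_m\in C^2(\Rn)$ be any sequence that
satisfies (W) and converges to $W$ locally uniformly, for example $W*\eta_{1/m}$. Set
$C_0:=\sup|F(\cdot,\cdot,0,0)|$ and $M:=\|u_0\|_\infty+C_0T$.

Given $\delta>0$, there is $R$ such that $|u_0(x)-u_0(y)|\leq\delta/2+R|x-y|$. By
Lemma~\ref{le:kernel}, we can choose $\e$ independent of $m$ with $k_{\e,m}(0)\leq\delta$ and
$k_{\e,m}(x)\geq R|x|-\delta/2$. Let $C_\delta$ be the supremum of $|F|$ over $\e|p|^2\leq4M$,
$|\lambda|\leq n/\e$. For $y\in\Rn$ we define
\begin{align*}
b^+(x,t)&:=\min\set{u_0(y)+\delta+k_{\e,m}(x-y)+C_\delta t,\ \|u_0\|_\infty+C_0t},\\
b^-(x,t)&:=\max\set{u_0(y)-\delta-k_{\e,m}(y-x)-C_\delta t,\ -\|u_0\|_\infty-C_0t}.
\end{align*}
Where the first entry is active we have $k_{\e,m}\leq2M$, and so $\e|\nabla k_{\e,m}|^2\leq4M$. By
Lemma~\ref{le:kernel}(iii), $b^+$ is a viscosity supersolution and $b^-$ is a viscosity subsolution
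of \eqref{regular} for $W_m$. They are bounded and Lipschitz, and $b^-\leq u_0\leq b^+$ at $t=0$. By
Lemma~\ref{le:stability} and Theorem~\ref{th:comparison}, every $b^-$ lies below every $b^+$.

Perron's method \cite[Section~4]{CIL} now gives a function $u_m$ between $\sup_{y,\delta}b^-$ and
$\inf_{y,\delta}b^+$ whose upper and lower semicontinuous envelopes are a viscosity subsolution and a
viscosity supersolution. In particular,
\begin{equation}\label{initial-bound}
|u_m|\leq M,\qquad|u_m(x,t)-u_0(x)|\leq2\delta+C_\delta t\quad\text{for all }\delta>0.
\end{equation}
Theorem~\ref{th:comparison} shows that the two envelopes agree. So $u_m$ is a continuous viscosity
solution.

Every subsequence has a further subsequence along which $u_m$ hypo-converge to some $\overline u$ and
$-u_m$ hypo-converge to some $-\underline u$. Then $\underline u\leq\overline u$, and both functions
satisfy \eqref{initial-bound}. By Lemma~\ref{le:stability}, $\overline u$ is a subsolution and
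$\underline u$ is a supersolution. Comparison gives $\overline u=\underline u=:u$, which implies
locally uniform convergence. Thus $u$ is a solution, and by uniqueness the whole sequence converges to
it. If $W\in C^2$, the choice $W_m=W$ shows that $u$ is the viscosity solution.

Finally, let $W_m\to W$ be an arbitrary sequence as in the theorem, with solutions $u_m$. By what we
have proved, there are $\tilde W_m\in C^2$ satisfying (W), with solutions $\tilde u_m$, such that
$|\tilde W_m-W_m|\leq1/m$ on $B_m$ and $|\tilde u_m-u_m|\leq1/m$ on $B_m\times[0,T-1/m]$. Then
$\tilde W_m\to W$, so $\tilde u_m\to u$, and hence $u_m\to u$ locally uniformly.
\end{proof}

The solutions for different $T$ agree on their common domain, since this is true of the approximating
viscosity solutions. They therefore define $u$ for all $t\geq0$.

\subsubsection{The evolution of sets}
\begin{proof}[Proof of Theorem~\ref{th:flow}]
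Let $u$ and $v$ be solutions whose initial data satisfy $\set{u_0<0}=\set{v_0<0}=E_0$. The function
\[
\sigma(s):=\min\big(0,\inf\set{v_0(x):u_0(x)\geq s}\big)
\]
is nondecreasing and vanishes for $s\geq0$. It is continuous at $0$ because $\overline{E_0}$ is
compact. Hence $\theta(s):=\int_1^2\sigma(\alpha s)\,d\alpha$ is continuous and nondecreasing, vanishes
for $s\geq0$, and satisfies $\theta(u_0)\leq\sigma(u_0)\leq v_0$. We approximate $\theta$ uniformly
from below by smooth functions with positive derivative. Proposition~\ref{pr:comparison} then gives
$\theta(u)\leq v$. So $u\geq0$ implies $v\geq0$, and by symmetry $\set{u<0}=\set{v<0}$.

To prove boundedness, choose $u_0\leq1$ with $u_0=1$ outside some ball $B_R$. Let
$C_1:=\sup|f(\cdot,\cdot,\cdot,0)|$. Let $\Theta$ be a nondecreasing Lipschitz function that equals
$\min u_0$ on $(-\infty,R]$ and $1$ on $[R+1,\infty)$. For every unit vector $e$, the function
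$\Theta(e\cdot x-C_1t)$ is a subsolution. Indeed, on $Q_\tau$ its sup-convolution is again a
nondecreasing function of $e\cdot x-C_1t$, so we may take $\lambda=0$ and a constant
$z\in\partial W(e)$. Constants are solutions for the same reason. By comparison, $u(x,t)=1$ for
$|x|\geq R+1+C_1t$. Thus $E_t$ is bounded.

Now let $W$ be crystalline and $f=f(\nu,\kappa_W)$. The functions $W_m$ in \eqref{Wm} decrease to
$W$, and each has a bounded, uniformly positive definite Hessian. For such a sequence,
\cite[Theorem~1.5]{GP18} states that the half-relaxed limits of the viscosity solutions $u_m$ are a
sub- and a supersolution in the sense of \cite{GP18}. By Theorem~\ref{th:wellposed}, both limits equal
$u$. On bounded time intervals $u$ is constant outside a compact set, and in this class the solutions
of \cite{GP18} are unique \cite[Theorem~1.4]{GP18}. The two evolutions therefore coincide.
\end{proof}

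\end{document}
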